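\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.15in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\kc}{k^\circ}
\newcommand{\Lotimes}{\otimes^{\mathrm L}}
\newcommand{\heading}[1]{\bigskip\noindent\textbf{#1.}\ }

\begin{document}

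\title{A Lefschetz principle for non-archimedean K\"ahler spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an algebraically closed non-archimedean field with residue field $\C$, such as the Novikov field. To every smooth proper $k$-analytic space $X$, algebraic or not, we attach a compact complex manifold $M$, unique up to deformation. We obtain three results:

(1) $X$ and $M$ have the same Hodge numbers, plurigenera and profinite fundamental group. Derived intersection numbers on $X$ are topological intersection numbers on $M$.

(2) If $X$ has projective reduction, or more generally a K\"ahler structure, then $M$ is K\"ahler, and $X$ and $M$ contain the same configurations of subvarieties.

(3) Non-archimedean K\"ahler spaces satisfy the Beauville--Bogomolov decomposition theorem. Over $\C(\!(t)\!)$ they have the homotopy types of compact K\"ahler manifolds, which responds to a question of Achinger.
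\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\heading{Motivations}
Two submanifolds of a compact complex manifold can be intersected by moving one of them, or by forming the derived tensor product of their structure sheaves. Over a non-archimedean field only the second method is available in general. This led Porta and Yu \cite{PY} to construct derived non-archimedean analytic spaces, with a view to counting curves on the spaces that occur in mirror symmetry. The natural targets for such counts are smooth proper spaces with a K\"ahler structure, for which Yu \cite{Yu} proved Gromov compactness. One expects these spaces to behave like compact K\"ahler manifolds, and their intersection numbers and curve counts to have the same meaning as in complex geometry.

For projective varieties in characteristic zero this is the classical Lefschetz principle: one embeds a field of definition into $\C$. For non-algebraic spaces that argument is unavailable, because a field embedding does not respect convergence. The analogy has therefore been tested one statement at a time, as with the properness of the Picard variety \cite{Li} and Hodge symmetry \cite{HL,Ach}.

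The purpose of this paper is to prove a Lefschetz principle for non-algebraic spaces in residue characteristic zero. It transfers geometric statements as well as numerical ones, including statements whose complex proofs rest on Yau's theorem.

\heading{Basic ideas and main results}
Let $k$ be an algebraically closed non-archimedean field with valuation ring $\kc$ and residue field $\C$. Other fields are discussed in Remark~\ref{rem:fields}.

\begin{defin}\label{def:kahler}
A \emph{K\"ahler structure} on a proper $k$-analytic space $X$ consists of a flat formal model $\fX$, with special fiber $X_0$, and a class $\kappa\in H^2(X_0(\C),\R)$ that is ample on every irreducible component of $X_0$. Here an ample class is a positive real combination of first Chern classes of very ample line bundles. We call $X$ \emph{K\"ahler} if it has such a structure.
\end{defin}

This covers the two notions in use. A space with projective reduction in the sense of Li \cite{Li} is clearly K\"ahler. The curvature of a K\"ahler structure in the sense of Yu \cite{Yu} is a collection of ample numerical classes on the components of a simple normal crossing special fiber, agreeing on double intersections. Such a collection comes from a class $\kappa$, because the Mayer--Vietoris spectral sequence degenerates at $E_2$.

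The idea is as follows. The special fiber $X_0$ is a compact complex space, so it has a \emph{convergent} versal deformation. The model $\fX$ is classified by a $\kc$-valued point $\sigma$ of the base. Let $S$ be the smallest analytic germ containing $\sigma$. Then $X$ is a kind of generic fiber of a proper holomorphic map $\cX\to S$, and we take for $M$ a very general complex fiber. We call $M$ a \emph{complex model} of $X$.

A property of subvarieties is called \emph{constructible} if it is generically constant in families, with the same value on complex and non-archimedean fibers (Definition~\ref{def:constructible}). Examples are conditions on dimension, smoothness, incidence and coherent cohomology, and the condition of being the graph of a morphism, of an embedding or of an \'etale map.

\begin{thm}[cf.\ Theorems \ref{thm:models}, \ref{thm:pi1}, \ref{thm:transfer} and Corollary \ref{cor:kahler}]\label{thm:main}
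Let $X$ be a connected smooth proper $k$-analytic space. It has complex models, and they are all deformation equivalent. A very general one, $M$, satisfies:
\begin{enumerate}[(i)]
\item Corresponding tensor bundles on $X$ and $M$ have cohomology groups of the same dimension.
\item The group $\pi_1(X)$ classifying finite \'etale covers of $X$ is isomorphic to the profinite completion of $\pi_1(M)$.
\end{enumerate}
Assume that $X$ is K\"ahler, and fix countably many constructible properties. Then $M$ can be chosen so that moreover:
\begin{enumerate}[(i)]
\setcounter{enumi}{2}
\item $M$ is K\"ahler.
\item For each of these properties, $X^r\times\PP^N$ and $M^r\times\PP^N$ contain the same number (in $\mathbb N\cup\{\infty\}$) of tuples of subvarieties with that property.
\end{enumerate}
\end{thm}

The main content of (iv) is the passage from $M$ back to $X$. It produces non-archimedean subvarieties and morphisms out of transcendental existence theorems. The construction also reconciles the two methods of intersection.

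\begin{thm}[cf.\ Theorem \ref{thm:intersection}]
Let $Y,Z\subset X$ be smooth subvarieties of complementary dimension. The Euler characteristic of their derived intersection equals the topological intersection number of the corresponding submanifolds of a complex model.
\end{thm}

\begin{thm}[cf.\ Theorem \ref{thm:BB}]
Let $X$ be a connected smooth proper K\"ahler space with torsion canonical bundle. Then a finite \'etale cover of $X$ is a product of an abeloid variety, projective Calabi--Yau manifolds and irreducible symplectic spaces.
\end{thm}

Achinger \cite[\S1]{Ach} asked what restrictions projective reduction imposes on the Betti homotopy type defined in \cite{AT}. We show that it imposes every restriction valid for compact K\"ahler manifolds, for instance formality.

\begin{thm}[cf.\ Theorem \ref{thm:homotopy}]
The geometric Betti homotopy type of a smooth proper K\"ahler space over $\C(\!(t)\!)$ is that of a compact K\"ahler manifold.
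\end{thm}

\heading{Outline of the paper}
Section~\ref{sec:definitions} defines the non-archimedean fibers of a complex analytic family, and Section~\ref{sec:fibers} compares them with the complex fibers. Complex models are constructed in Section~\ref{sec:models}, and their fundamental groups are computed in Section~\ref{sec:pi1}. In Section~\ref{sec:taming} we turn a K\"ahler structure into a closed $2$-form taming the family. Section~\ref{sec:transfer} proves the transfer of subvarieties. Section~\ref{sec:applications} contains the applications.

\heading{Notations and terminology}
We fix a coefficient field $\C\subset\kc$. By $k$-analytic spaces we mean rigid analytic spaces, and we use formal models as in \cite{BL}. A flat formal model of a proper space is proper \cite{Te1}.

Complex spaces are Hausdorff and second countable, and may be non-reduced. In both categories a \emph{variety} is a reduced irreducible space, and subvarieties are closed. A subset of a complex variety is \emph{thin} if it is closed, analytic and nowhere dense. A point is \emph{very general} if it avoids a suitable countable union of thin subsets. A \emph{tensor bundle} on a smooth space is a Schur functor of $\Omega^1$ tensored with an integer power of the canonical bundle $K$.

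\heading{Related works and further developments}
Classifying a formal model by the versal deformation of its special fiber is an idea of Conrad and Gabber; see \cite[\S13]{BMS}. We apply it to the convergent deformations of Grauert and Douady \cite{Gr,Do}. The study of general fibers through relative cycle spaces goes back to Fujiki \cite{Fu} and Campana, and has a model-theoretic form due to Moosa \cite{Mo}. The duality argument of Section~\ref{sec:taming} is that of Sullivan \cite{Su} and Harvey--Lawson \cite{HaL}.

The closest earlier results are cohomological. Achinger \cite{Ach} proved Hodge symmetry for spaces with projective reduction over discretely valued fields of residue characteristic zero. K.-W.~Chen \cite{Ch} proved the $\partial\bar\partial$-lemma for the nearby fibers of a semistable complex degeneration carrying a class as in Definition~\ref{def:kahler}. Petrov's counterexamples to Hodge symmetry \cite{Pe} show that Theorem~\ref{thm:main} fails over $p$-adic fields.

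For part (iii) and the applications that depend on it, we use the solution of the Streets--Tian conjecture in the recent preprint of S.~Chen and F.~Zheng \cite{CZ}. Parts (i), (ii) and (iv) do not use it.

We do not compare the virtual invariants of moduli stacks of stable maps \cite{PY2,PY3} with the Gromov--Witten invariants of $M$. That would require a version of Construction~\ref{con:fiber} for derived stacks.

\section{Basic definitions}\label{sec:definitions}

\begin{defin}
A \emph{$k$-point} $\tau$ of a complex space $T$ consists of a point $t\in T$, called its \emph{center}, and a local $\C$-algebra homomorphism $\tau\colon\cO_{T,t}\to\kc$. It \emph{lies in} a closed analytic subset $A$ if $t\in A$ and $\tau$ kills the ideal of $A$. It is \emph{generic} if $T$ is a variety and $\tau$ is injective.
\end{defin}

Since $\fm_t$ is finitely generated, $\tau(\fm_t)\subset\varpi\kc$ for some $\varpi$ with $0<|\varpi|<1$. Hence $\tau$ extends to the completion of $\cO_{T,t}$. It follows that taking $k$-points commutes with fiber products, and that the $k$-points of $\C^r$ are the elements of $(\kc)^r$.

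As $\kc$ is a domain, a $k$-point lying in $A\cup A'$ lies in $A$ or in $A'$. A generic $k$-point lies in no thin subset. Every $k$-point becomes generic when $T$ is replaced by an irreducible representative of the germ defined by the prime ideal $\ker\tau$.

Call a compact complex space \emph{algebraic} if it is the analytification of a proper $\C$-scheme. This depends only on its reduction: Moishezon spaces are algebraic spaces \cite[Theorem 7.3]{Ar2}, and an algebraic space whose reduction is a scheme is a scheme. By GAGA, closed subspaces and finite covers of such spaces are algebraic, and so are morphisms, coherent sheaves and their cohomology.

\begin{construction}\label{con:fiber}
Let $Y\to T$ be a proper holomorphic map, and let $\tau$ be a $k$-point whose center $t$ has algebraic fiber. The restriction $Y^{(j)}$ of $Y$ to $\cO_{T,t}/\fm_t^j$ is algebraic. The schemes
\[ Y^{(j)}\otimes_{\cO_{T,t}/\fm_t^j}\kc/\varpi^j,\qquad j\ge1, \]
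form a proper formal scheme $\widehat Y_\tau$ over $\kc$, independent of $\varpi$. Its generic fiber $Y_\tau$ is a proper $k$-analytic space, the \emph{fiber of $Y$ at $\tau$}. In the same way a coherent sheaf $F$ on $Y$ gives coherent sheaves $\widehat F_\tau$ and $F_\tau$.
\end{construction}

This construction is functorial. It commutes with change of the base $T$, fiber products, closed immersions, pullbacks, cokernels, tensor products, Fitting ideals and relative differentials.

From now on, a \emph{point} $x$ of the base of a family means either a complex point, or a $k$-point over whose center the fibers are algebraic. In both cases $Y_x$ denotes the fiber.

\begin{defin}
A \emph{presentation} of a proper $k$-analytic space $X$ is a proper holomorphic map $\cX\to S$ to a variety, with a generic $k$-point $\sigma$ of $S$ and an isomorphism $\cX_\sigma\simeq X$.
\end{defin}

\begin{defin}\label{def:constructible}
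Let $P$ be a property of finite diagrams of spaces and coherent sheaves that makes sense both for compact complex spaces and for proper $k$-analytic spaces. We call $P$ \emph{constructible} if, for every such diagram of spaces proper over a complex variety $T$, there is a thin subset $B\subset T$ such that $P$ holds for the fibers at all points outside $B$, or at none of them.
\end{defin}

\section{Properties of the fibers}\label{sec:fibers}

Our tool in this section is Hironaka's flattening theorem \cite{Hi}. Let $Y\to T$ be proper, with $T$ a variety, and take finitely many coherent sheaves on $Y$. Then there are a thin subset $B\subset T$ and a locally finite composition of blowups $T'\to T$, with centers over $B$, such that the strict transforms of the sheaves are flat over $T'$. The strict transform is the pullback modulo its sections supported over $B$.

Every $k$-point $\tau$ outside $B$ lifts to $T'$. Indeed, suppose we blow up $(f_0,\dots,f_r)$, numbered so that $|\tau(f_0)|$ is maximal. Then $\tau(f_0)\ne0$, and the elements $\tau(f_i)/\tau(f_0)\in\kc$ define a $k$-point of the chart of $f_0$.

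\begin{lem}\label{lem:lifting}
Let $Y\to T$ be a proper surjective map of complex varieties, and let $A\subset Y$ be thin. There is a thin subset $B\subset T$ such that every complex point (resp.\ $k$-point) outside $B$ lifts to a complex point (resp.\ $k$-point) of $Y$ outside $A$.
\end{lem}

\begin{proof}
Flatten $\cO_Y$ and $\cO_A$, and let $Y'\supset A'$ be the strict transforms. The fibers of $Y'\to T'$ are nonempty of pure dimension $e=\dim Y-\dim T$, and those of $A'$ have smaller dimension. So each fiber $Y'_{t'}$ has a point $y\notin A'$. This settles the case of complex points.

Lift a $k$-point outside $B$ to a $k$-point $\tau'$ of $T'$ with center $t'$, choose $y$ as above, and put $R=\cO_{T',t'}/\ker\tau'$. By flatness, $\cO_{Y',y}\otimes R$ has dimension $\dim R+e$. Dividing it by lifts of a system of parameters of the fiber gives a finite local $R$-algebra $R'$ of dimension at least $\dim R$. As $R$ is a domain, $R\to R'$ is injective.

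Since $k$ is algebraically closed, $R\to\kc$ extends to $R'\to k$. By integrality the extension takes values in $\kc$ and is local. The resulting $k$-point of $Y'$ lies neither in $A'$ nor over $B$. Hence its image in $Y$ does not lie in $A$.
\end{proof}

\begin{lem}\label{lem:generic}
Let $g\colon Y\to T$ be proper, with $T$ a variety. Let $F,G$ be coherent sheaves on $Y$ and let $q\in\Z$. Each of the following holds for the points $x$ outside some thin subset.
\begin{enumerate}[(i)]
\item A given short exact sequence of coherent sheaves stays exact on $Y_x$.
\item Whether $F_x=0$ is independent of $x$.
\item The fiber of $R^qg_*F$ at $x$ maps isomorphically to $H^q(Y_x,F_x)$, and its dimension is independent of $x$.
\item The dimension of $H^q(Y_x,F_x\Lotimes G_x)$ is independent of $x$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $u\colon F\to G$ is an isomorphism over the complement of a thin subset $B$, and that $\tau$ lies outside $B$. Then $u_\tau$ is an isomorphism. To see this, choose a germ $h$ in the ideal of $B$ with $\tau(h)\neq0$. Near the compact fiber over the center, a power of $h$ kills the kernel and cokernel of $u$. So there is a map $v$ with $uv=h^N$ and $vu=h^N$, and $\tau(h)$ is invertible on $Y_\tau$.

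Flatten $\cO_Y$ and the given sheaves. By the preceding observation, passing to strict transforms changes neither the fibers of the sheaves nor those of their direct images, at points outside a thin subset. Moreover, thin subsets of $T'$ have thin images in $T$. We may therefore assume that $Y$ and the sheaves are flat over $T$. For a sequence $0\to F_1\to F_2\to F_3\to0$, we flatten $F_2$ and $F_3$ and replace $F_1$ by the kernel of the resulting surjection. Now (i) follows from the flatness of $F_3$.

If $F\ne0$, its support maps properly and openly to $T$, hence onto $T$. So all complex fibers of $F$ are nonzero. The sheaf $\widehat F_\tau$ is then nonzero and $\kc$-flat, so $F_\tau\neq0$. This proves (ii).

Let $E$ be $F$ or $F\Lotimes G$, and let $t$ be the center of $\tau$. By Grauert's coherence theorem, the stalk $(Rg_*E)_t$ is represented by a bounded above complex $C$ of finite free $\cO_{T,t}$-modules. By flatness, the formation of $E$ commutes with derived base change. So $C/\fm_t^jC$ computes its cohomology on $Y^{(j)}$. Apply GAGA, extend scalars to $\kc/\varpi^j$, pass to the limit and invert $\varpi$. We find that $C\otimes_\tau k$ computes the cohomology of $F_\tau$, respectively of $F_\tau\Lotimes G_\tau$. Likewise $C/\fm_tC$ computes the cohomology on $Y_t$.

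Remove the thin subset where one of the finitely many nonzero sheaves $R^ig_*E$, $i\ge q$, is not locally free. At the remaining points $H^q$ commutes with these base changes, and its dimension is the generic rank of $R^qg_*E$. This proves (iii) and (iv).
\end{proof}

\begin{cor}\label{cor:constructible}
The following properties, and their finite Boolean combinations, are constructible.
\begin{enumerate}[(i)]
\item One closed subspace is contained in another; two morphisms are equal.
\item A space is smooth of pure dimension $d$; it is moreover connected.
\item A morphism of smooth equidimensional spaces is \'etale, a closed immersion, or an isomorphism.
\item A cohomology group of a tensor bundle on a smooth equidimensional space has a given dimension.
\end{enumerate}
\end{cor}

\begin{proof}
We use Lemma~\ref{lem:generic} throughout. The inclusion $Z\subset Z'$ means that $\cO_Z\to\cO_{Z\cap Z'}$ has zero kernel. Two morphisms are equal when their equalizer is the whole source. This gives (i).

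In characteristic zero, a space is smooth of pure dimension $d$ exactly when $\Omega^1$ is locally free of rank $d$. This says that the $d$-th Fitting ideal is $\cO$ and the previous one is $0$. Connectedness then means $h^0(\cO)=1$.

A morphism as in (iii) is \'etale when the dimensions agree and the relative differentials vanish. Being proper, it is a closed immersion when its diagonal is the whole fiber square. It is an isomorphism when it is an \'etale closed immersion and both spaces have the same $h^0(\cO)$.

For (iv), only negative powers of $K$ need comment. Let $L$ be the top exterior power of the relative differentials. The map $L\otimes L^\vee\to\cO$ is an isomorphism over the complement of a thin subset. So $(L^\vee)_x=K_{Y_x}^{-1}$ there.
\end{proof}

In particular, being the graph of a morphism between smooth spaces is constructible. So is an identity between composites of such morphisms, since composites are computed by fiber products of graphs.

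\section{Existence of complex models}\label{sec:models}

We now show that every proper $k$-analytic space, together with its closed subspaces, arises from Construction~\ref{con:fiber}.

\begin{prop}\label{prop:spreading}
\begin{enumerate}[(i)]
\item Let $\fX$ be a flat proper formal scheme over $\kc$. There are a flat proper holomorphic map $\cX\to S$ and a generic $k$-point $\sigma$ of $S$ with $\widehat\cX_\sigma\simeq\fX$.
\item Let $\cY\to S$ be proper, let $\sigma$ be a $k$-point of $S$ whose center has algebraic fiber, and let $Z_1,\dots,Z_q$ be closed subspaces of $\cY_\sigma$. There are a map $T\to S$, a generic $k$-point $\tau$ of $T$ over $\sigma$, and $T$-flat closed subspaces $\cZ_i\subset\cY\times_ST$ with $(\cZ_i)_\tau=Z_i$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $A_0=\C$ and $A_j=\kc/\varpi^j$ for $j\ge1$. Every element of $A_j$ is the sum of a complex number and a nilpotent element. So $A_j$ is the filtered union of its artinian local $\C$-subalgebras of finite dimension. Flat proper finitely presented schemes over $A_j$, and morphisms between them, descend to such subalgebras \cite[\S\S8, 11.2]{EGA}.

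(i) Let $\cX\to(S,0)$ be a versal deformation of the compact complex space $\fX\otimes A_0$ \cite{Gr,Do}. We construct compatible maps $\sigma_j\colon\cO_{S,0}\to A_j$ and isomorphisms $\theta_j\colon\sigma_j^*\cX\simeq\fX\otimes A_j$, starting from the tautological ones for $j=0$.

Descend $\fX\otimes A_{j+1}$ to a flat proper scheme over an artinian subalgebra $R\subset A_{j+1}$. After enlarging $R$, both $\sigma_j$ and $\theta_j$ are defined over its image $R'\subset A_j$. By versality they lift along the surjection $R\to R'$, and by GAGA the lifted isomorphism is algebraic. This gives $\sigma_{j+1}$ and $\theta_{j+1}$. In the limit we obtain a $k$-point $\sigma$ with $\widehat\cX_\sigma\simeq\fX$. Finally, replace $S$ by the germ defined by $\ker\sigma$.

(ii) The closure of $Z_i$ in $\widehat\cY_\sigma$ is flat over $\kc$, hence topologically of finite presentation \cite[\S1]{BL}. Modulo $\varpi^j$, it descends to a flat family of subspaces over an artinian subalgebra of $A_j$ containing the image of $\sigma$. That family defines a map to the relative Douady space of $\cY/S$ \cite{Po}. These maps are unique, so they are compatible as $j$ varies. They define a $k$-point of the Douady space over $\sigma$. Taking all $i$ together gives a $k$-point $\tau$ of its $q$-th fiber power over $S$. Let $T$ be the germ defined by $\ker\tau$.
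\end{proof}

\begin{cor}\label{cor:variety}
Being a variety of dimension $d$ is constructible.
\end{cor}

\begin{proof}
A nonempty proper space fails to be a variety exactly when it has nonzero coherent ideals $I',I''$ with $I'I''=0$. Call such a pair a \emph{splitting}. Being a splitting is constructible by Corollary~\ref{cor:constructible}(i).

Let $Z\to T$ be proper and surjective. The general complex fibers of $Z_{\mathrm{red}}$ are reduced, and the general fibers of its normalization are their normalizations (cf.\ \cite[\S1]{Fu}). By Stein factorization, there is thus a thin $B$ outside which the complex fibers are all varieties, or none is.

In the first case, suppose that $Z_\tau$ has a splitting, with $\tau$ outside $B$. Spread it out over a variety $T'\to T$ by Proposition~\ref{prop:spreading}(ii). A general complex point of $T'$ maps outside $B$ and gives a splitting of the fiber there, a contradiction.

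In the second case, the general fibers have a family of splittings after a finite surjective base change. If they are non-reduced, use a suitable power of the nilradical of $Z$. Otherwise, pass to a dominant component of the Stein factorization of the normalization, over which one component of the general fiber is separated from the others. By Lemma~\ref{lem:lifting}, $Z_\tau$ has a splitting for all $\tau$ outside a thin subset.

Finally, the dimension of a variety is the least $d$ for which the $d$-th Fitting ideal of $\Omega^1$ is nonzero.
\end{proof}

Let $(\cX\to S,\sigma)$ be a presentation of a connected smooth proper space $X$. By Corollary~\ref{cor:constructible} and generic flatness, there is a thin subset whose complement $S^\circ$ is a manifold over which $\cX$ is a submersion, with connected fibers of dimension $\dim X$. The fibers over $S^\circ$ are the \emph{complex models} of $X$.

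\begin{thm}\label{thm:models}
Every connected smooth proper $k$-analytic space $X$ has complex models, and any two are deformation equivalent. For any presentation and very general $s$, corresponding tensor bundles on $X$ and $\cX_s$ have cohomology groups of the same dimension.
\end{thm}

\begin{proof}
Existence is Proposition~\ref{prop:spreading}(i), and the last assertion is Corollary~\ref{cor:constructible}(iv). The models from one presentation are deformation equivalent because $S^\circ$ is connected.

Given a second presentation $(\cX'\to S',\sigma')$, spread out the diagonal of $X\times X$ over a variety $T\to S\times S'$. Since $\sigma$ and $\sigma'$ are generic, a general complex point of $T$ maps to $S^\circ\times S'^\circ$. The subspace it parametrizes is the graph of an isomorphism between the two fibers.
\end{proof}

\begin{rem}\label{rem:fields}
Let $X$ be smooth and proper over any non-archimedean field of residue characteristic zero. A formal model involves only countably many coefficients, so it is defined over a complete subfield with countable residue field. If the special fiber is projective, we can include an ample bundle in the data. By Kaplansky's theorem the subfield embeds isometrically into the Hahn field $\C(\!(t^{\R})\!)$. Our results apply to the space obtained over that field.
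\end{rem}

\section{Comparison of fundamental groups}\label{sec:pi1}

\begin{thm}\label{thm:pi1}
If $M$ is a complex model of $X$, then $\pi_1(X)$ is isomorphic to the profinite completion of $\pi_1(M)$.
\end{thm}

\begin{proof}
Two profinite groups with the same finite quotients are isomorphic if one of them is topologically finitely generated \cite[\S3.2]{RZ}. So it suffices to show, for each finite group $G$, that $X$ has a connected $G$-torsor if and only if $M$ does. Being a connected $G$-torsor is constructible, and all complex models are diffeomorphic.

Let $X'\to X$ be a connected $G$-torsor. Choose presentations of $X$ and $X'$, with bases $S$ and $S'$. Spread out the graphs of $X'\to X$ and of the elements of $G$ over a variety $T\to S\times S'$. A general complex point of $T$ gives a connected $G$-torsor over a complex model.

Conversely, let $\varphi\colon\pi_1(M)\to G$ be surjective. By spreading out a rational point of $X$, we may assume that the presentation $\cX\to S$ has a section. The fundamental group of $\cX|_{S^\circ}$ is then $\pi_1(M)\rtimes\pi_1(S^\circ)$. The stabilizer $\Gamma\subset\pi_1(S^\circ)$ of $\varphi$ has finite index, because $\pi_1(M)$ is finitely generated. The map $\varphi$ extends to a homomorphism $\pi_1(M)\rtimes\Gamma\to G$ that is trivial on $\Gamma$.

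By the Grauert--Remmert theorem \cite[XII, 5.4]{SGA1}, a finite \'etale cover of the complement of a thin subset of a normal variety extends uniquely to a finite normal cover. Applied to the normalization of $S$, it extends the cover defined by $\Gamma$ to a finite surjection of varieties $S'\to S$. Applied to the normalization of the dominant component of $\cX\times_SS'$, it extends the torsor defined by $\varphi$ to a finite map $\cX'\to\cX\times_SS'$ with an action of $G$.

Over the center of $\sigma$ the fibers of $\cX'$ are finite over algebraic fibers, hence algebraic. Outside a thin subset $A\subset S'$, the map $\cX'_x\to\cX_x$ is a connected $G$-torsor. By Lemma~\ref{lem:lifting}, $\sigma$ lifts to a $k$-point outside $A$. This gives a connected $G$-torsor over $X$.
\end{proof}

\begin{cor}\label{cor:simply}
Being smooth and connected with no nontrivial connected finite \'etale cover is constructible.
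\end{cor}

\begin{proof}
Let $Y\to T$ be a submersion of manifolds with connected fibers outside a thin subset $B$, and let $\tau$ lie outside $B$. Restricting to the germ defined by $\ker\tau$ gives a presentation of $Y_\tau$. Its general complex fibers lie over $T\setminus B$, where all fibers are diffeomorphic. Now apply Theorem~\ref{thm:pi1}.
\end{proof}

\section{K\"ahler structures and taming forms}\label{sec:taming}

The class $\kappa$ of a K\"ahler structure need not have type $(1,1)$ on nearby complex fibers. The goal of this section is to show that it is nevertheless represented by a taming form, and that this suffices to control cycles.

For a complex space locally embedded in $U\subset\C^n$ with ideal $I$, smooth forms are the smooth forms on $U$ modulo the differential ideal generated by $I$ and $\bar I$. They form a complex of fine sheaves, and they can be evaluated on Zariski tangent vectors. The map from the constant sheaf $\R$ to this complex assigns to each real cohomology class a closed form, unique up to exact forms. We say that the form \emph{represents} the class.

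\begin{defin}
A complex space is \emph{tamed} if it carries a closed real $2$-form $\alpha$ with $\alpha(v,Jv)>0$ for every nonzero Zariski tangent vector $v$. A presentation is tamed if its total space is.
\end{defin}

\begin{prop}\label{prop:taming}
Let $Y$ be a compact analytic subset of a complex space $\cX$. If some $\kappa\in H^2(Y,\R)$ is ample on every irreducible component $Y_1,\dots,Y_m$ of $Y$, then a neighborhood of $Y$ is tamed.
\end{prop}

\begin{proof}
The cohomology of a compact subset is the colimit of the cohomology of its neighborhoods. So we can extend $\kappa$ to a neighborhood and represent it there by a closed form $\alpha_0$. Choose a Hermitian form on the Zariski tangent spaces of $\cX$. Let $\Sigma$ be the compact space of pairs $(y,v)$ with $y\in Y$ and $v\in T_y\cX$ a unit vector. A real $2$-form $\beta$ defines a continuous function $\hat\beta(y,v)=\beta(v,Jv)$ on $\Sigma$.

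It suffices to find a real $1$-form $\gamma$ with $\hat\alpha_0+\widehat{d\gamma}>0$, because this positivity persists near $Y$. Suppose there is none. The Hahn--Banach theorem then gives a probability measure $\mu$ on $\Sigma$ with
\[ \int\widehat{d\gamma}\,d\mu=0\quad\text{for all }\gamma,\qquad\int\hat\alpha_0\,d\mu\le0. \]
In each local embedding, $\mu$ defines a closed positive current of bidimension $(1,1)$. Write $\mu=\sum\mu_i$, where $\mu_i$ is the part lying over $Y_i\setminus(Y_1\cup\dots\cup Y_{i-1})$. The restriction of a closed positive current to an analytic subset is closed, by the Skoda--El Mir theorem \cite[III, \S2]{De}. Hence each $\mu_i$ kills exact forms, and by a cutoff also those defined only near $Y_i$. We will reach a contradiction by showing that $\int\hat\alpha_0\,d\mu_i>0$ whenever $\mu_i\ne0$.

Let $(\rho_a)$ be a partition of unity near $Y_i$, and let $f_{aj}$ be local generators of the reduced ideal of $Y_i$. Put $\chi=\sum\rho_a|f_{aj}|^2$. At points of $Y_i$, the function attached to the exact form $\sqrt{-1}\,\partial\bar\partial\chi$ is $2\sum\rho_a|df_{aj}(v)|^2$. Its integral vanishes, so $\mu_i$ is concentrated on the vectors $v\in T_yY_i$.

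Let $\iota\colon Y_i\to\PP^N$ be a closed immersion, with local holomorphic extensions $\iota_a$ to $\cX$. Embed $\PP^N$ smoothly in a Euclidean space, and let $r$ be a tubular retraction. Then $F=r\circ\sum\rho_a\iota_a$ is a smooth map from a neighborhood of $Y_i$ to $\PP^N$. At $y\in Y_i$ all the $\iota_a$ take the same value, so $F(y)=\iota(y)$ and $dF_y=\sum\rho_a\,d\iota_a$. On $T_yY_i$ this differential equals $d\iota$, which is injective and complex linear.

Therefore the pullback by $F$ of the Fubini--Study form has positive integral against $\mu_i$. It represents an extension of $c_1(\iota^*\cO(1))$. By hypothesis, $\alpha_0$ differs near $Y_i$ from a positive combination of such forms by an exact form. So $\int\hat\alpha_0\,d\mu_i>0$, as required.
\end{proof}

\begin{thm}[Chen--Zheng \cite{CZ}]\label{thm:CZ}
A compact complex manifold carrying a closed real $2$-form with positive definite $(1,1)$-part admits a K\"ahler metric.
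\end{thm}

\begin{cor}\label{cor:kahler}
A connected smooth proper K\"ahler space has a tamed presentation. The complex models in a tamed presentation are K\"ahler.
\end{cor}

\begin{proof}
Apply Proposition~\ref{prop:spreading}(i) to the model that carries $\kappa$, and Proposition~\ref{prop:taming} to the central fiber. By properness we can shrink $S$ so that all of $\cX$ is tamed. The second assertion follows from Theorem~\ref{thm:CZ}.
\end{proof}

\begin{lem}\label{lem:cycles}
Let $\cY\to S$ be proper, with $\cY$ tamed. The connected components of the relative Barlet space of $d$-cycles of $\cY/S$ are proper over $S$.
\end{lem}

\begin{proof}
We use the theory of cycle spaces \cite{Ba,BM,Fu}. Write the taming form as $\alpha=\beta+\omega+\bar\beta$, with $\beta$ of type $(2,0)$ and $\omega$ Hermitian. On a submanifold of dimension $d$,
\[ \alpha^d=\sum_j\frac{d!}{(d-2j)!\,j!^2}\;\omega^{d-2j}\wedge\beta^j\wedge\bar\beta^j, \]
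and every term is nonnegative. So $\int_Z\omega^d\le\int_Z\alpha^d$ for every effective $d$-cycle $Z$.

The function $Z\mapsto\int_Z\alpha^d$ is continuous. Along a holomorphic disc of cycles it is the direct image of a closed current, so it is constant. Thus volumes are bounded on each connected component. By Bishop's theorem, the cycles of bounded volume supported in a given compact set form a compact set. The lemma follows.
\end{proof}

\section{Comparison of subvarieties}\label{sec:transfer}

\begin{thm}\label{thm:transfer}
Let $(\cY\to S,\sigma)$ be a tamed presentation of a proper $k$-analytic space $Y$. Let $P$ be a constructible property of $q$-tuples of closed subspaces, which may refer to further proper spaces, morphisms and sheaves given over $S$. For very general $s\in S$, the spaces $Y$ and $\cY_s$ contain the same number, in $\mathbb N\cup\{\infty\}$, of $q$-tuples of subvarieties with property $P$.
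\end{thm}

\begin{proof}
By Corollary~\ref{cor:variety}, we may include in $P$ the condition that the subspaces are varieties. For each $n$, consisting of $n$ distinct $q$-tuples with property $P$ is a constructible property of $nq$-tuples. So it suffices to show that, for very general $s$, a tuple with property $P$ exists in $Y$ if and only if one exists in $\cY_s$.

Let $C$ be the space of $q$-tuples of cycles in the fibers of $\cY\to S$. It has countably many irreducible components, and they are proper over $S$ by Lemma~\ref{lem:cycles}. Over a subvariety $T\subset C$ we have $q$ reduced incidence subspaces of $\cY\times_ST$. Choose a thin subset $B_T\subset T$ outside which their complex fibers are reduced and the truth value of $P$ is constant. Call $T$ \emph{good} if this value is true.

Start with the irreducible components $T$ of $C$, continue with the irreducible components of each $B_T$, and so on. The dimension drops at each step. We obtain a countable collection of subvarieties such that the sets $T\setminus B_T$ cover $C$. Consequently, if $\cY_s$ contains a tuple with property $P$, then $s$ lies in the image of a good member of the collection. By properness these images are closed analytic subsets of $S$.

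Suppose first that some good $T$ maps onto $S$. By Lemma~\ref{lem:lifting}, the point $\sigma$ and all complex points outside a thin subset lift to points outside $B_T$. So $Y$ and the general $\cY_s$ both contain a tuple with property $P$.

Suppose now that every good $T$ has thin image. Then the very general $\cY_s$ contains no such tuple. Assume that $Y$ contains one. Spread it out over a variety $T'\to S$, with a generic $k$-point $\tau$ over $\sigma$. As $P$ holds at $\tau$, it holds at all complex points of $T'$ outside a thin subset. These points map into the union of the images of the good $T$. By Baire's theorem, all of $T'$ maps into one of these images. Then $\sigma$ lies in a thin subset of $S$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Only (iv) remains. If $\cX\to S$ is a tamed presentation of $X$, then $\cX\times_S\dots\times_S\cX\times\PP^N$ is a presentation of $X^r\times\PP^N$. It is tamed by the sum of the pullbacks of $\alpha$ and of the Fubini--Study form. Apply Theorem~\ref{thm:transfer} to each of the countably many properties.
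\end{proof}

\begin{rem}\label{rem:parameters}
The properties may refer to finitely many closed subspaces of $X$ given in advance. Indeed, spreading them out does not change the central fiber of the presentation, which can therefore be tamed again. Thus counts of curves with prescribed incidence and contact conditions along given subvarieties are the same on $X$ and on $M$.
\end{rem}

\section{Applications}\label{sec:applications}

Throughout this section $X$ is connected, smooth and proper.

\subsection{Derived intersections}

Let $Y,Z\subset X$ be smooth subvarieties of complementary dimension. Let $W$ be their fiber product over $X$ in the $\infty$-category of derived $k$-analytic spaces \cite[Theorem 6.5]{PY}. Put $\chi(W)=\sum_i(-1)^i\chi(\pi_i\cO_W^{\mathrm{alg}})$. By Proposition~\ref{prop:spreading}, there is a presentation $\cX\to S$ in which $Y$ and $Z$ are the fibers of closed subspaces $\cY$ and $\cZ$.

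\begin{thm}\label{thm:intersection}
For general $s$, the number $\chi(W)$ equals the intersection number $[\cY_s]\cdot[\cZ_s]$ in the oriented manifold $\cX_s$. In particular, it can be computed by a $C^\infty$ perturbation.
\end{thm}

\begin{proof}
By \cite[Propositions 3.17 and 6.2]{PY}, we have $\cO_W^{\mathrm{alg}}\simeq\cO_Y\Lotimes_{\cO_X}\cO_Z$. On a smooth fiber of dimension $n$, such a complex has cohomology only in degrees between $-n$ and $n$. So Lemma~\ref{lem:generic}(iv) gives $\chi(W)=\chi(\cO_{\cY_s}\Lotimes\cO_{\cZ_s})$. By the Riemann--Roch theorem for compact complex manifolds \cite{Le}, this equals
\[ \int_{\cX_s}\mathrm{ch}(\cO_{\cY_s})\,\mathrm{ch}(\cO_{\cZ_s})\,\mathrm{td}(\cX_s). \]
The two Chern characters begin with the classes of $\cY_s$ and $\cZ_s$, whose product already has top degree.
\end{proof}

\subsection{The decomposition theorem}

An \emph{abeloid variety} is a connected smooth proper $k$-analytic group. Let $V$ be connected, smooth and proper, with $\pi_1(V)=1$. We call $V$ \emph{Calabi--Yau} if $\dim V\ge3$, the bundle $K_V$ is trivial, and $H^0(\Omega_V^p)=0$ for $0<p<\dim V$. We call $V$ \emph{irreducible symplectic} if $H^0(\Omega^2_V)$ is spanned by an everywhere nondegenerate form.

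Both conditions are constructible. This follows from Corollaries~\ref{cor:constructible} and~\ref{cor:simply}, with two remarks. A line bundle on $V$ is trivial when it and its inverse have nonzero sections. In dimension $2m$, nondegeneracy means that $H^0(\Omega^2)^{\otimes m}\otimes\cO\to\Omega^{2m}$ is onto. In a family $g$, this map is generically the fiber of $(g^*g_*\Omega^2)^{\otimes m}\to\Omega^{2m}$, by Lemma~\ref{lem:generic}(iii).

\begin{lem}\label{lem:covers}
A finite \'etale cover $X'$ of a K\"ahler space $X$ is K\"ahler.
\end{lem}

\begin{proof}
Let $(\fX,\kappa)$ be a K\"ahler structure. Let $\mathcal A$ be a torsion-free coherent model on $\fX$ of the direct image of $\cO_{X'}$. For large $N$, the sheaf $\cO_\fX+\varpi^N\mathcal A$ is closed under multiplication. It defines a flat model of $X'$ that is finite over $\fX$. The pullback of $\kappa$ is ample on each component of its special fiber.
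\end{proof}

\begin{thm}\label{thm:BB}
Assume that $X$ is K\"ahler and $K_X$ is torsion. Then there is a finite \'etale cover
\[ A\times V_1\times\dots\times V_l\longrightarrow X, \]
where $A$ is an abeloid variety and each $V_i$ is either projective and Calabi--Yau, or irreducible symplectic.
\end{thm}

\begin{proof}
Let $M$ be as in Theorem~\ref{thm:main}. It is K\"ahler, and $K_M$ is torsion by part (i). We recall the decomposition theorem for $M$ \cite{Be}. For a Ricci-flat metric, the universal cover is an isometric product $\C^q\times V$. Here $V=\prod V_i$ is a product of simply connected compact manifolds, each projective Calabi--Yau or irreducible symplectic. The group $\pi=\pi_1(M)$ acts by pairs of isometries of $\C^q$ and $V$. A subgroup of finite index acts trivially on $V$ and as a lattice of translations on $\C^q$.

By part (ii), $\pi_1(X)$ has an open subgroup isomorphic to $\widehat\Z^{2q}$. Using Lemma~\ref{lem:covers}, replace $X$ by the corresponding cover and choose $M$ anew. The group $\pi$ is finitely generated and virtually abelian, so it embeds into its profinite completion. Thus $\pi$ is now abelian and torsion-free.

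We claim that all factors can now be found inside $M$. The kernel of the action of $\pi$ on $\C^q$ is finite, as $V$ is compact, and so it is trivial. Every element of $\pi$ commutes with a lattice of translations, so it acts on $\C^q$ by a translation. Let $\Lambda\subset\pi$ be the kernel of the action on $V$. Put $A=\C^q/\Lambda$ and $G=\pi/\Lambda$. Then
\[ M=(A\times V)/G, \]
where the finite group $G$ acts freely on the torus $A$ and faithfully on $V$. So $\{0\}\times V$ embeds into $M$, and hence so does each $V_i$. If $v\in V$ has trivial stabilizer, then $A\times\{v\}$ embeds as well.

Consider the following subvarieties of products of copies of $M$ and of a projective space:
\begin{itemize}
\item the images of $A$ and of the $V_i$;
\item the origin of $A$ and the graphs of its addition and inversion;
\item the graphs of projective embeddings of the Calabi--Yau factors;
\item the graph of the \'etale map $A\times\prod V_i\to M$.
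\end{itemize}
Through diagonals and linear embeddings we regard them as subvarieties of a single $M^r\times\PP^N$. Being a configuration of this kind, with factors of the stated types, is constructible. There are only countably many shapes of such configurations, so we may assume that all of them were listed when $M$ was chosen. By part (iv), such a configuration exists for $X$. The resulting \'etale map is finite because its source is proper.
\end{proof}

\subsection{Projectivity and rational curves}

\begin{cor}
Assume that $X$ is K\"ahler of dimension $n$.
\begin{enumerate}[(i)]
\item We have $h^{p,q}(X)=h^{q,p}(X)$ for all $p,q$.
\item If $H^0(X,\Omega^2_X)=0$, or if $X$ has $n$ algebraically independent meromorphic functions, then $X$ is projective.
\item If $K_X$ has negative degree on some curve, then it has negative degree on some rational curve.
\end{enumerate}
\end{cor}

\begin{proof}
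Take $M$ as in Theorem~\ref{thm:main}. Assertion (i) follows from Hodge symmetry on $M$.

(ii) Under the first hypothesis, $M$ is projective by Kodaira's theorem. Under the second, the closure of the graph of the functions is a subvariety of $X\times\PP^n$ of dimension $n$, generically \'etale over both factors. This is a constructible condition on the Fitting ideals of the relative differentials. So $M$ is Moishezon and K\"ahler, hence projective by Moishezon's theorem. In both cases the graph of an embedding $M\to\PP^N$ transfers to $X$.

(iii) Embed the normalization of the curve in $\PP^3$ and transfer its graph to $M$. The degree of $K$ on it is a difference of Euler characteristics, so it is preserved. Hence $K_M$ is not nef. If $K_M$ is not pseudoeffective, then $M$ is uniruled by Ou's theorem \cite[Theorem 1.1]{Ou}, and a free rational curve has negative $K_M$-degree. If $K_M$ is pseudoeffective but not nef, a $K_M$-negative rational curve exists by Cao--H\"oring \cite{CH}, whose hypothesis is Ou's theorem in lower dimensions. Transfer the graph of this curve to $X$.
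\end{proof}

\subsection{Homotopy types}

Let now $X$ be smooth and proper over $\C(\!(t)\!)$; Definition~\ref{def:kahler} applies without change. Take a regular model whose special fiber has simple normal crossing support. The homotopy type $\Psi_{\mathrm{rig}}(X)\to S^1$ of \cite{AT} is the Kato--Nakayama space of the logarithmic special fiber. We call its fiber the \emph{geometric Betti homotopy type} of $X$.

\begin{thm}\label{thm:homotopy}
If $X$ is K\"ahler, its geometric Betti homotopy type is that of a compact K\"ahler manifold.
\end{thm}

\begin{proof}
Let $(\fX,\kappa)$ be a K\"ahler structure. After an admissible blowup, $\fX$ is regular and its special fiber $\sum m_iD_i$ has simple normal crossing support \cite{Te2}. Adding a small multiple of a relatively ample class to the pullback of $\kappa$ gives a K\"ahler structure on the new model.

The model $\fX$ is induced by a formal arc in the base of a versal deformation of its special fiber. By Artin approximation \cite{Ar1}, some convergent arc agrees with it modulo $t^2$. We obtain a flat proper family $\cX\to\Delta$ over a disc that agrees with $\fX$ modulo $t^2$.

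Along the central fiber, $\cX$ and $\fX$ have the same dimension and the same cotangent spaces. So $\cX$ is smooth there. A congruence $t\equiv u\prod z_i^{m_i}$ modulo $t^2$, with $u$ a unit, becomes an equality after changing $u$. So the central fiber of $\cX$ is again the normal crossing divisor $\sum m_iD_i$.

Let $I_i$ be the ideal of $D_i$. The logarithmic special fiber is determined by the line bundles $I_i/tI_i$, their maps to $\cO/t\cO$, and the multiplication $\bigotimes(I_i/tI_i)^{\otimes m_i}\simeq t\cO/t^2\cO$. These data depend only on the reduction modulo $t^2$. Hence $\cX$ and $\fX$ have the same logarithmic special fiber.

By \cite{NO}, the Kato--Nakayama space of $\cX$ is a fiber bundle over that of a small disc. The geometric Betti homotopy type of $X$ is therefore that of $\cX_t$ for small $t\ne0$. This manifold is K\"ahler by Proposition~\ref{prop:taming} and Theorem~\ref{thm:CZ}.
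\end{proof}

\end{document}
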